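# White's quadratic conjecture for representable matroids, and cubic generation for all matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** White conjectured in 1980 that the toric ideal of a matroid is generated by quadrics. We prove this for every matroid representable over some field. In particular, the ideal of every torus orbit closure in a Grassmannian is generated by linear and quadratic forms. We also prove that the toric ideal of an arbitrary matroid is generated in degree at most three. Both results extend to discrete polymatroids.

## 1. Introduction

Let $M$ be a matroid and $\Bbbk$ a field. The *toric ideal* $I_M$ is the kernel of
$$\Bbbk[z_B: B\text{ a basis of }M]\longrightarrow \Bbbk[t,x_e:e\in E],\qquad z_B\longmapsto t\prod_{e\in B}x_e .$$
White proved that the quotient ring is normal [Wh77]. Hibi, Lasoń, Matsuda, Michałek and Vodička determined when it is Gorenstein for graphic matroids [HLMMV], and Lasoń and Michałek did so in general [LM20]. The main open problem about these rings, recalled at the start of [HLMMV], concerns their equations.

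**Conjecture** (White [Wh80]). *The ideal $I_M$ is generated by quadrics.*

Herzog and Hibi extended the question to discrete polymatroids [HH].

**Previous results.** The conjecture is known for several classes, including graphic matroids [Bl], matroids of rank three [Ka], strongly base orderable matroids [LM14], and paving matroids [Bo, YY]. Ercan recently proved it for regular matroids, split matroids, spikes, binary matroids with no $P_9$ or $P_9^*$ minor, and matroids of rank or corank at most five [Er].

For general matroids the conjecture holds up to saturation [LM14]. The best general bound on the degrees of generators is $\max\{2,\min(r,|E|-r)\}$, where $r$ is the rank [Er]. It improves Lasoń's bound $(r+3)!$ [Las].

Two stronger statements fail already for binary matroids. Symmetric exchange binomials need not generate $I_M$ [Lar], and $I_M$ need not have a quadratic Gröbner basis [BCLLM, DFMR].

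**New results.** Call a discrete polymatroid *representable* if its rank function is $A\mapsto\dim\sum_{i\in A}U_i$ for subspaces $U_i$ of a vector space over some field. This field is unrelated to $\Bbbk$.

**Theorem A.** *The toric ideal of every representable matroid, and of every representable discrete polymatroid, is generated by quadrics.*

**Theorem B.** *The toric ideal of every matroid, and of every discrete polymatroid, is generated in degree at most three.*

An *$m$-partition* of a set of elements is a partition of it into $m$ bases. Theorem B rests on the following result.

**Theorem C.** *Let $m\ge3$, $p\in X$ and $q\notin X$. If $X$ and $X-p+q$ both have $m$-partitions, then they have $m$-partitions with $m-2$ bases in common.*

Lasoń conjectured that one common basis exists for every $m\ge2$ [Las]. This is false for $m=2$ [Er], and Theorem C proves all the remaining cases.

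Up to rescaling coordinates, the ideal of a torus orbit closure in a Grassmannian, inside its linear span, is the toric ideal of a representable matroid [GGMS]. So Theorem A has the following consequence.

**Corollary.** *Over any algebraically closed field, the homogeneous ideal of the closure of a maximal-torus orbit in a Plücker-embedded Grassmannian is generated in degrees one and two.*

We do not prove quadratic generation for non-representable matroids. For those, Theorem B reduces White's conjecture to triples of bases.

Section 3 proves Theorems B and C by exchange arguments. What remains of Theorem A is degree three, which Sections 4–7 treat homologically. A cubic generator would give a "partial determinant" in a Koszul complex, and we show that it must agree with the full determinant on all relevant bases.

## 2. Preliminaries

We use three standard facts; see [Sch, Chapters 39 and 42].

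* **Matroid partition** (Edmonds [Ed]). The unions of $m$ independent sets are the independent sets of a matroid $M^{(m)}$. A set $X$ is such a union if and only if $|A|\le m\,r(A)$ for all $A\subseteq X$.
* **Multiple exchange** (Greene [Gr]). If $B,B'$ are disjoint bases and $A\subseteq B$, there is $A'\subseteq B'$ such that $(B\setminus A)\cup A'$ and $(B'\setminus A')\cup A$ are bases.
* **Triangular exchange.** Let $B$ be a basis, with distinct $f_1,\dots,f_t\in B$ and $e_1,\dots,e_t\notin B$. Suppose $B-f_j+e_i$ is a basis for $i=j$ and is not a basis for $i<j$. Then replacing all the $f_i$ by the $e_i$ gives a basis.

Suppose the ground set of $M$ has a $k$-partition. Call a basis *usable* if it occurs in some $k$-partition of the ground set. Let $\Gamma(M)$ be the graph on usable bases in which two bases are adjacent when they occur in a common $k$-partition. The following reduction is essentially Blasiak's [Bl].

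Consider a polymatroid of positive rank. Its toric ideal is spanned by binomials
$$z_{x_1}\cdots z_{x_k}-z_{x'_1}\cdots z_{x'_k},\qquad \textstyle\sum x_j=\sum x'_j=w .$$
Take $w_i$ copies of each element $i$, and call a set of copies independent if its vector of multiplicities is independent in the polymatroid. This defines a matroid $M$. If the polymatroid is representable, then so is $M$: by Rado's theorem, it is represented by $w_i$ generic vectors in each $U_i$ over an extension field.

Both monomials lift to $k$-partitions of the ground set of $M$. If $\Gamma(M)$ is connected, these are joined by a sequence of $k$-partitions in which consecutive ones share a basis. The binomial then lies in the ideal generated by binomials of degree $k-1$. Hence Theorems A and B follow from the next two statements.

**Theorem 2.1.** *If $k\ge4$, then $\Gamma(M)$ is connected.*

**Theorem 2.2.** *If $k=3$ and $M$ is representable, then $\Gamma(M)$ is connected.*

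## 3. Arbitrary matroids

### Proof of Theorem C

Given an $m$-partition $(B_1,\dots,B_m)$ of $X$, form a digraph on $X+q$. Draw an arc $e\to f$ of *colour* $i$ if $f\in B_i$, $e\notin B_i$ and $e\notin\operatorname{cl}(B_i-f)$. Equivalently, $f$ lies in the fundamental circuit of $e$ in $B_i$.

Let $R$ be the set reachable from $q$. Each $B_i\cap R$ spans $R$, so $|R|=m\,r(R)+1$. Thus $R\not\subseteq X-p+q$, and $p$ is reachable.

Choose a partition and a path $q=e_0\to\dots\to e_\ell=p$ with $\ell$ as small as possible. Subject to that, make the longest initial segment using at most two colours as long as possible. We claim that this segment is the whole path.

Suppose not. Consecutive arcs have different colours. So, after renumbering, the segment uses colours $1,2$ and ends at $e_{j+1}$, where
$$e_j\in B_1,\qquad e_{j+1}\in B_2,\qquad e_{j+2}\in B_3 .$$
Let $L_t$ be the set of vertices at distance at most $t$ from $q$. Then $e_t\in L_t\setminus L_{t-1}$, and
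$$L_t\subseteq\operatorname{cl}(B_i\cap L_{t+1})\quad\text{for all }i,t. \tag{1}$$
Apply multiple exchange to $A=B_1\cap L_j$. It gives $A'\subseteq B_3$ and bases
$$B_1'=(B_1\setminus A)\cup A',\qquad B_3'=(B_3\setminus A')\cup A .$$
We have $A'\subseteq L_{j+1}$. Indeed, if $f\in A'\setminus L_{j+1}$, then (1) gives $B'_3\subseteq \operatorname{cl}(B_3-f)$, which is impossible.

Every arc $e_{t-1}\to e_t$ of the path is still an arc for the new partition. Only colours $1$ and $3$ need checking.

* *Colour $1$, with $t\le j$.* The fundamental circuit of $e_{t-1}$ in $B_1$ lies in $A+e_{t-1}$. It is therefore also its fundamental circuit in $B_3'$, and the arc now has colour $3$.
* *Colour $3$, so $t\ge j+2$.* Here $e_t\in B_3'$, and $A\subseteq\operatorname{cl}(B_3-e_t)$ by (1). Hence $\operatorname{cl}(B_3'-e_t)=\operatorname{cl}(B_3-e_t)$.
* *Colour $1$, with $t\ge j+3$.* Here $e_t\in B_1'$, and $A'\subseteq\operatorname{cl}(B_1-e_t)$ by (1). Hence $\operatorname{cl}(B_1'-e_t)=\operatorname{cl}(B_1-e_t)$.

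The path now uses only colours $2$ and $3$ up to $e_{j+2}$. This contradiction proves the claim.

Finally, replace each $e_t$ by $e_{t-1}$ in the basis containing $e_t$. The path has no shortcuts, so triangular exchange shows that the result is an $m$-partition of $X-p+q$. At most two bases have changed. ∎

### Proof of Theorem 2.1

Put $m=k-1\ge3$ and $N=M^{(m)}$. Let $B\ne B'$ be usable, so that $X=E\setminus B$ and $E\setminus B'$ are bases of $N$. It suffices to find a usable basis in the component of $B$ that has more elements in common with $B'$.

For $e\in B'\setminus B$ and $f\in B\setminus B'$, draw $e\to f$ if $B-f+e$ is a basis of $M$. Draw $f\to e$ if $X-e+f$ is a basis of $N$. By basis exchange, every vertex has an outgoing arc. Take a shortest directed cycle
$$f_1\to e_1\to f_2\to\dots\to f_t\to e_t\to f_1 .$$
It has no chords. By triangular exchange, replacing the $f_i$ by the $e_i$ in $B$ gives a basis $B''$ whose complement $X''$ is a basis of $N$. So $B''$ is usable and closer to $B'$. We show that $X$ and $X''$ have $m$-partitions with a common basis. That basis is then adjacent to both $B$ and $B''$.

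Let $C_i$ be the fundamental $N$-circuit of $f_i$ in $X$. It contains $e_i$ and no other $e_j$. Matroid partition gives $|C_i-f_i|=m\,r(C_i)$. Hence each basis of an $m$-partition of $X$ meets $C_i$ in a basis of $C_i$. It therefore meets $T_i=C_1\cup\dots\cup C_i$ in a basis of $T_i$. Thus
$$|X''\cap T_i|=|X\cap T_i|=m\,r(T_i),$$
and each basis of an $m$-partition of $X''$ also meets $T_i$ in a basis of $T_i$.

Put $T_0=\emptyset$, $T_{t+1}=E$, and $M_i=(M|T_i)/T_{i-1}$. We have shown that the restrictions of $X$ and $X''$ to the ground set of $M_i$ have $m$-partitions in $M_i$. For $i\le t$ the two restrictions differ by replacing $e_i$ with $f_i$, and for $i=t+1$ they are equal. By Theorem C, in each $M_i$ we can choose the two partitions with the same first basis. A union of bases of $M_1,\dots,M_{t+1}$ is a basis of $M$, so these choices combine to give the required partitions. ∎

## 4. Sparse vector configurations

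From now on, vector spaces are finite-dimensional over an algebraically closed field $\mathbb F$. Configurations of vectors are indexed families, so vectors may repeat. We write $S^nV$ for the symmetric power.

For a configuration $Y$ in $V$ and $\mu\in\{1,2\}$, put
$$d(W)=d_Y(W)=\mu\dim W-|Y\cap W| .$$
This function on subspaces is submodular. So among the subspaces containing $W$ there is a largest one minimizing $d$, the *closure* $\overline W$. It is spanned by $W$ and elements of $Y$. Closure is idempotent and, by submodularity, order-preserving.

A subspace $F$ is *closed* exactly when $d(W)>d(F)$ for all $W\supsetneq F$. The configuration $Y\setminus F$ in $V/F$ has the function $W/F\mapsto d(W)-d(F)$.

In Sections 4 and 5 we take $\mu=2$ and assume that $Y$ is *sparse*, meaning that $d(W)>0$ for every $W\neq0$. The quotient of any configuration by a closed subspace is sparse.

A *point* is a closed subspace with $d=1$. A *line* is a closed subspace with $d=2$ that contains a point. Points and lines may have any dimension. Every subspace with $d=1$ lies in a point, namely its closure.

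If $P\ne P'$ are points, then $d(P+P')\ge2$, so $P\cap P'=0$ by submodularity. For a set $J$ of points, let $\operatorname{Rel}(J)$ be the kernel of $\bigoplus_{P\in J}P\to V$. Then
$$d\Big(\sum_{P\in J}P\Big)\le |J|-2\dim\operatorname{Rel}(J). \tag{2}$$
The left side is at least $2$ when $|J|\ge2$. In particular, *any three points are linearly independent*. More generally, if $U$ is the sum of $u\le2$ points outside $J$, then
$$\dim\ker\Big(\bigoplus_{P\in J}P\to V/U\Big)\le\max\Big\{0,\frac{|J|+u-2}2\Big\}. \tag{3}$$

**Lemma 4.1.** *Let $\pi:\bigoplus P_i\to V$ and $\pi':\bigoplus P_i'\to V'$ be linear maps. Suppose that, for every nonempty index set $J$, the kernels of their restrictions to the summands in $J$ have total dimension less than $|J|$. Then $\bigoplus (P_i\otimes P_i')\to V\otimes V'$ is injective.*

*Proof.* A block-diagonal tensor whose nonzero blocks are indexed by $J$ has rank at least $|J|$. Applying $\pi$ and $\pi'$ lowers its rank by at most the sum of the two kernel dimensions. ∎

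**Lemma 4.2.** *In each statement, $P$ ranges over all points.*

1. *The map $\bigoplus (P\otimes P)\to V\otimes V$ is injective.*
2. *If $g_P\in P\cdot V\subseteq S^2V$ and $\sum g_P=0$, then the number of $P$ with $g_P\notin S^2P$ is not one.*
3. *If $g_P\in S^2P\cdot V\subseteq S^3V$ and $\sum g_P=0$, then the number of $P$ with $g_P\notin S^3P$ is neither one nor two.*

*Proof.* Part 1 follows from Lemma 4.1 and (3).

For part 2, suppose $g_P\in S^2P$ for all $P\ne A$. Apply polarization, $vw\mapsto v\otimes w+w\otimes v$, and project to $V/A\otimes V/A$. By Lemma 4.1 and (3), every $g_P$ with $P\ne A$ has zero polarization. Hence so does $g_A$. In a basis adapted to $A$, it therefore contains no product of two distinct variables, so $g_A\in S^2A$.

For part 3, suppose $g_P\in S^3P$ for all $P\ne A,B$. Put $U=A\oplus B$ and $h=\sum_{P\ne A,B}g_P$. If $\gamma\in V^*$ vanishes on $U$, then the derivative of $g_P$ along $\gamma$ lies in $S^2P$ for every $P$, including $A$ and $B$. By part 1, each of these derivatives has zero polarization. For $P\ne A,B$, the restriction $\gamma|_P$ is arbitrary. So all second derivatives of these $g_P$ vanish.

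If $\operatorname{char}\mathbb F\neq2$, it follows that $h$ is a linear combination of cubes of variables, in any basis.

In characteristic $2$ we show that $h=0$. Write $W^{(2)}$ for the space of squares of elements of $W$. Multiplication embeds $V^{(2)}\otimes V$ in $S^3V$, and vanishing of the second derivatives means that $g_P\in P^{(2)}\otimes P$. Every monomial of $h=-g_A-g_B$ has at least two factors in $U$, so $h$ maps to zero in $(V/U)^{(2)}\otimes V$. Passing to squares preserves the kernel dimensions in (3). Lemma 4.1, with $u=2$ in the first factor and $u=0$ in the second, gives $h=0$.

In a basis adapted to $A\oplus B$, the forms $g_A$ and $g_B$ have no common monomial. In every characteristic, their sum is a combination of cubes of variables. Hence $g_A\in S^3A$ and $g_B\in S^3B$. ∎

**Lemma 4.3.** *There is no nonempty set of incident point–line pairs with either of these properties:*

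1. *each line that occurs does so at least four times, and each point that occurs does so at least twice;*
2. *each line and each point that occurs does so at least three times.*

*Proof.* A line $L$ is spanned by $Y\cap L$, since otherwise that nonzero span would have $d\le0$. Its points partition $Y\cap L$. So if it has $n_L$ points, their relation space $R_L$ has dimension $(n_L-2)/2$.

Suppose $\mathcal L$ is a family of at least two lines whose spaces $R_L\subseteq\bigoplus_P P$ are linearly independent. Let $J$ be any set of points, with $k_L$ of them on $L$. Enlarge $J$ by all points on these lines. The sum of the enlarged set strictly contains a line, so it has $d\ge3$. Then (2) gives
$$3\le |J|+\sum_{L\in\mathcal L}(n_L-k_L)-\sum_{L\in\mathcal L}(n_L-2)=|J|-\sum_{L\in\mathcal L}(k_L-2). \tag{4}$$

We claim that the $R_L$ are always independent. Otherwise, take a minimal dependent family and a relation $\sum\rho_L=0$ with $0\ne\rho_L\in R_L$. The support of $\rho_L$ consists of $s_L\ge4$ points. Let $J$ be the union of the supports. Each of its points lies in at least two supports, so $|J|\le\frac12\sum s_L$.

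Two lines share at most one point, since two points on a line have that line as the closure of their sum. So the family has at least five lines. Delete a line $L_0$ with $s_{L_0}$ minimal. The remaining family is independent, and
$$\sum_{L\ne L_0}(s_L-2)-|J|\ \ge\ \sum_{L\ne L_0}\Big(\frac{s_L}2-2\Big)-\frac{s_{L_0}}2\ \ge\ -2 .$$
This contradicts (4), and the claim follows.

Thus (4) holds for every family of at least two lines. Apply it to the lines and points occurring in a set of $t$ pairs as in the statement. In case 1 we have $\sum(k_L-2)\ge t/2\ge|J|$. In case 2 we have $\sum(k_L-2)\ge t/3\ge |J|$. Both contradict (4). ∎

## 5. A vanishing theorem for flag cycles

The *order* of a form $f$ along a subspace $W$ is the largest $n$ with $f\in(W)^n$, where $(W)$ is the ideal generated by $W$. The zero form has infinite order.

Suppose $f\in S^NV$ has order at least $n_s$ along $W_s$, where $W_1\subset\dots\subset W_t$ and $n_1\le\dots\le n_t$. Its *initial part* for these data lies in
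$$S^{n_1}W_1\otimes S^{n_2-n_1}(W_2/W_1)\otimes\dots\otimes S^{N-n_t}(V/W_t).$$
In an adapted basis, it consists of the monomials with exactly $n_s$ factors in $W_s$ for every $s$. It is linear in $f$ and independent of the basis.

A *flag of length $\ell$* is a chain $\mathbf F=(F_1\subset\dots\subset F_\ell)$ of closed subspaces with $d(F_s)=s$. Its members are spanned by elements of $Y$, so there are finitely many flags.

A *flag cycle* of length $\ell$ and degree $N$ assigns a form $f_{\mathbf F}\in S^NV$ to each such flag, subject to one condition: whenever all members but one are fixed, the sum over the remaining member is zero. For a nonzero flag cycle, let $m_s$ be the least order of $f_{\mathbf F}$ along $F_s$, over all flags. Then $m_1\le\dots\le m_\ell\le N$.

Fix $s$ and a flag attaining $m_s$. Take initial parts in $S^{m_s}F_s\otimes S^{N-m_s}(V/F_s)$, and apply a suitable linear functional to one factor. This gives two operations.

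* **Down at $s$.** Fixing $F_s,\dots,F_\ell$ gives a nonzero flag cycle of length $s-1$ and degree $m_s$, with orders at least $m_1,\dots,m_{s-1}$. Flags not contained in $F_s$ receive zero.
* **Up at $s$.** Fixing $F_1,\dots,F_s$ gives a nonzero flag cycle in $V/F_s$ of length $\ell-s$ and degree $N-m_s$, with first order at least $m_{s+1}-m_s$.

**Proposition 5.1.** *The following hold in every sparse configuration.*

$(\mathrm A_\ell)$ *For $\ell\ge1$, no nonzero flag cycle of length $\ell$ and degree at most $\ell$ has $m_1\ge2$.*

$(\mathrm B_\ell)$ *For $\ell\ge2$, no nonzero flag cycle of length $\ell$ and degree $\ell+1$ has $m_s\ge s+1$ for all $s$.*

*Proof.* We begin with two inequalities for nonzero flag cycles. The first is
$$N\ge2m_1\ \text{ if }\ell=2,\qquad m_3\ge2m_1\ \text{ if }\ell\ge3. \tag{5}$$
Suppose $\ell=2$ and $N<2m_1$, and consider the flags with $f_{\mathbf F}\ne0$. Each point that occurs does so at least twice. Each line that occurs does so at least four times: any three points are independent, and a monomial of degree $N$ cannot have $m_1$ factors in each of two of them. This contradicts Lemma 4.3. The case $\ell\ge3$ follows by going down at $3$.

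Second, going up at $s$ shows that
$$(\mathrm A_{\ell-s})\ \text{ and }\ N-m_s\le\ell-s\quad\Longrightarrow\quad m_{s+1}\le m_s+1. \tag{6}$$

Statement $(\mathrm A_1)$ is trivial, and (5) gives $(\mathrm A_2)$, $(\mathrm A_3)$ and $(\mathrm B_2)$. We proceed by induction, assuming both statements for smaller lengths.

**Proof of $(\mathrm A_\ell)$ for $\ell\ge4$.** A counterexample has $m_3\ge4$ by (5), and hence $m_2\ge3$ by (6). Since $m_\ell\le\ell$, there is a least $s$ with $m_s\le s$. Then $s\ge4$ and $m_s=s$. Going down at $s$ contradicts $(\mathrm B_{s-1})$.

**Proof of $(\mathrm B_\ell)$ for $\ell\ge3$.** Take a counterexample. Let
$$\bar f_{\mathbf F}\in S^2F_1\otimes F_2/F_1\otimes\dots\otimes F_\ell/F_{\ell-1}$$
be the initial part of $f_{\mathbf F}$ for the orders $2,3,\dots,\ell+1$. Let $\Sigma$ be the set of flags with $\bar f_{\mathbf F}\ne0$.

*Step 1: $\Sigma$ is empty.* Take a flag in $\Sigma$ and vary only $F_s$. In the resulting relation, take initial parts along the fixed members $F_t$, with orders $t+1$. Then apply a suitable linear functional to all tensor factors except the one in which $F_s$ varies.

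* For $s=1$, we get a relation in $S^3F_2$ as in Lemma 4.2(3). So at least three choices of $F_1$ give flags in $\Sigma$.
* For $1<s<\ell$, we get a relation in $S^2(F_{s+1}/F_{s-1})$ as in Lemma 4.2(2), for the points $F_s/F_{s-1}$ of $V/F_{s-1}$. So at least two choices of $F_s$ give flags in $\Sigma$.
* For $s=\ell$, we get a linear relation in $V/F_{\ell-1}$ with a nonzero term. Again there are at least two choices.

Consider the pairs $(F_1,F_2)$ occurring in $\Sigma$. Each line occurs with at least three points. Each point also occurs with at least three lines. To see this, start with a flag in $\Sigma$. Varying $F_2$ gives a second line $F_2'\subset F_3$. Varying $F_3$ instead to $F_3'$, and then varying $F_2$, gives a line $F_2''\subset F_3'$ different from $F_2$. Distinct points of $V/F_2$ meet trivially, so $F_3\cap F_3'=F_2$, and hence $F_2''\ne F_2'$. Lemma 4.3 now shows that $\Sigma$ is empty.

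*Step 2: $m_1\ge3$.* Suppose $m_1=2$. Choose $t\ge1$ maximal such that some $f_{\mathbf F}$ has nonzero initial part along $F_1,\dots,F_t$ for the orders $2,\dots,t+1$. By Step 1, $t<\ell$. Fix these members, take initial parts, and apply a suitable functional to all factors but the last. We obtain a nonzero flag cycle in $V/F_t$ whose length and degree are both $\ell-t$. Its first order is at least $2$, by maximality of $t$. This contradicts $(\mathrm A_{\ell-t})$.

*Step 3.* Since $m_1\ge3$, we may apply (6) with $s=1$ and $s=2$. Together with (5), this gives $2m_1\le m_3\le m_1+2$, a contradiction. ∎

## 6. Filtering the Koszul complex

Let $(a_e)_{e\in E}$ be any configuration spanning a space $V$ of dimension $r$, and let $\mu\in\{1,2\}$. Here a *flat* is a subspace spanned by some of the $a_e$. We identify $E$ with the standard basis of $\mathbb F^E$, and write $e_Y$ for the wedge product of $Y\subseteq E$ in a fixed order.

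On $S(V)\otimes\bigwedge\mathbb F^E$, let $\partial$ be the Koszul differential, given by $\partial e=a_e$. We use the strand
$$K^i=S^iV\otimes\textstyle\bigwedge^{\mu r-i}\mathbb F^E,\qquad \partial:K^i\to K^{i+1}.$$
For a flat $W$, put $J_Y(W)=(W)^{d_Y(W)+1}$, read as the unit ideal when $d_Y(W)<0$. For a chain $\sigma$ of flats, put
$$K^i_\sigma=\bigoplus_{|Y|=\mu r-i}\Big(S^iV\cap\bigcap_{W\in\sigma}J_Y(W)\Big)e_Y .$$
Thus $K_\emptyset=K$, and $K_W$ is spanned by the products having more than $\mu\dim W$ factors from $W$ or $\mathbb F^{E\cap W}$. Each $K_\sigma$ is a subcomplex. Let $R$ be the kernel of $\mathbb F^E\to V$.

**Lemma 6.1.** *Each $K_\sigma$ is exact in positive degrees. The kernel of $\partial$ on $K^0$ is $\bigwedge^{\mu r}R$. Its kernel on $K_W^0$ is spanned by wedge products of elements of $R$ with more than $\mu\dim W$ factors supported on $E\cap W$.*

*Proof.* Choose a basis $B\subseteq E$ containing a basis of each $W\in\sigma$. In the standard basis of $\mathbb F^E$, replace each $e\notin B$ by its fundamental circuit vector $c_e\in R$. The new basis is adapted to every $\mathbb F^{E\cap W}$ with $W\in\sigma$.

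Now $S(V)\otimes\bigwedge\mathbb F^E$ is the tensor product of $\bigwedge R$ and the Koszul complex of $B$. Split it according to the monomial in the $c_e$ and the multidegree in $\mathbb N^B$. Then $K_\sigma$ is a sum of such pieces. The pieces of nonzero multidegree are exact. The others are spanned by products of the $c_e$ and lie in $K^0$. ∎

For $p\ge-1$, put $C^i_p=\bigoplus_{|\sigma|=p+1}K_\sigma^i$. Let $b:C_p^i\to C_{p-1}^i$ be the simplicial boundary, the alternating sum of the inclusions obtained by omitting a flat. It commutes with $\partial$. The complex $(C^i_\bullet,b)$ is a direct sum of complexes $C(Y)$, one for each $Y$ of size $\mu r-i$.

Let $T_Y$ be the closure of $0$ with respect to $d_Y$. It is a flat, and $d_Y(T_Y)\le0$ is the minimum of $d_Y$.

**Lemma 6.2.** *Let $|Y|=\mu r-i$ and $T=T_Y$.*

1. *If $d_Y(T)<0$, then $C(Y)$ is exact.*
2. *If $d_Y(T)=0$, then $C(Y)$ is quasi-isomorphic to the complex on chains of closed flats strictly containing $T$, with coefficient spaces*
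$$S^i(V/T)\cap\bigcap_{W\in\sigma}(W/T)^{d_Y(W)+1}.$$
*The map replaces flats by their closures, discards chains with repetitions or with $T$ as a member, and reduces coefficients modulo $T$.*
3. *$H_p(C(Y))=0$ for $p\ge\max\{0,i-1\}$.*
4. *If $\mu=2$ and $i\ge3$, then also $H_{i-2}(C(Y))=0$.*

*Proof.* We have $J_Y(W)\subseteq J_Y(\overline W)$. So the usual prism homotopy
$$[W_0,\dots,W_p]\longmapsto\sum_s(-1)^s[W_0,\dots,W_s,\overline{W_s},\dots,\overline{W_p}],$$
in which chains with repetitions are zero, respects the coefficient spaces. It shows that taking closures is a homotopy equivalence onto the subcomplex of closed chains.

In that subcomplex, the terms with coefficient in $J_Y(T)$ form a cone with apex $T$, which is exact. If $d_Y(T)<0$, this cone is everything. If $d_Y(T)=0$, the quotient by it is the complex in part 2, as one sees using a basis adapted to each chain.

In that quotient, the values of $d_Y$ along a chain with nonzero coefficient space increase strictly and lie in $\{1,\dots,i-1\}$. This gives part 3.

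Finally, let $\mu=2$. A cycle in degree $i-2$ is a flag cycle in the sparse quotient $V/T$. It has length $i-1$, degree $i$, and orders $m_s\ge s+1$. So it vanishes by $(\mathrm B_{i-1})$. ∎

**Proposition 6.3.**

1. *Suppose $\Omega\in K^0$ satisfies $\partial\Omega=0$ and is supported on sets $Y$ with $d_Y(T_Y)<0$. Then $\Omega=\sum_W\Omega_W$, with $\Omega_W\in K^0_W$ and $\partial\Omega_W=0$.*
2. *Let $\mu=2$ and $c_0\in C_0^1$. If $\partial c_0\in bC_1^2$, then $bc_0=\partial\Psi$ for some $\Psi\in\sum_WK_W^0$.*

*Proof.* In part 1, put $q=0$ and write $\Omega=bc_0$ with $c_0\in C_0^0$, by placing the $Y$-term at the flat $T_Y$. In part 2, put $q=1$.

We construct $c_p\in C_p^{p+q}$ with $bc_{p+1}=\partial c_p$. At each stage, $\partial c_p$ is a $b$-cycle in $C_p^{p+q+1}$. For $q=0$ it is a $b$-boundary by Lemma 6.2(3). For $q=1$ it is a $b$-boundary by hypothesis when $p=0$, and by Lemma 6.2(4) when $p\ge1$. The double complex is bounded, so eventually $\partial c_p=0$.

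Suppose $\partial c_p=0$ with $p\ge1$. By Lemma 6.1, $c_p=\partial g$ for some $g$. Replacing $c_{p-1}$ by $c_{p-1}-bg$ leaves $bc_{p-1}$ unchanged and makes $\partial c_{p-1}=0$. Descending in this way, we may assume $\partial c_0=0$ without changing $bc_0$. This proves part 1. In part 2, Lemma 6.1 gives $c_0=\partial g$, and we take $\Psi=bg$. ∎

The case $\mu=1$ is needed only for the next lemma. We regard $\bigwedge^2V$ as the space of alternating tensors in $V\otimes V$.

**Lemma 6.4.** *Let $Y$ be a sparse configuration of $2r-2$ vectors $a_e$ in a space $V$ of dimension $r$. Suppose $\tau\in\bigwedge^2V$ vanishes in $\bigwedge^2(V/\operatorname{span}I)$ whenever $I\subseteq Y$ is independent and $Y\setminus I$ is a basis. Then $\tau\in\sum_P\bigwedge^2P$, where $P$ ranges over the points.*

*Proof.* We may assume $r\ge2$. Sparsity implies that $Y$ spans $V$, so its relation space $R\subseteq\mathbb F^Y$ has dimension $r-2$. Consider the dual configuration, consisting of the coordinate functionals $a_e^*\in R^*$. Its bases are the complements of the bases of $Y$. Its relation space is $V^*$, embedded in $\mathbb F^Y$ by evaluation.

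Fix a determinant on $V$, and define
$$\Omega\in\textstyle\bigwedge^{r-2}V^*\subseteq\bigwedge^{r-2}\mathbb F^Y,\qquad \Omega(v_1,\dots,v_{r-2})=\det(\tau\wedge v_1\wedge\dots\wedge v_{r-2}).$$
By hypothesis, the coefficient of $\Omega$ at every basis of the dual configuration is zero. Apply Proposition 6.3(1) and Lemma 6.1 to the dual configuration with $\mu=1$. They express $\Omega$ as a sum of nonzero products $\gamma_1\wedge\dots\wedge\gamma_{r-2}$ with $\gamma_j\in V^*$. For each product there is a flat $W\subseteq R^*$ such that $n>\dim W$ of its factors vanish on $A=\{e:a_e^*\notin W\}$.

Let $U=\operatorname{span}(a_e:e\in A)$. By duality, $\dim W=r-2-|A|+\dim U$. Therefore
$$r-1-|A|+\dim U\ \le\ n\ \le\ r-\dim U .$$
Since $n\le r-2$, the set $A$ is nonempty, and sparsity gives $2\dim U-|A|\ge1$. So equality holds throughout. Hence $U$ lies in a point, and the $n$ factors span the annihilator of $U$. The bivector corresponding to the product therefore lies in $\bigwedge^2U$. ∎

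## 7. Proof of Theorem 2.2

Represent $M$ by $3r$ vectors $(a_e)_{e\in E}$ spanning a space $V$ of dimension $r$, and use Section 6 with $\mu=2$. The space $\bigwedge^{2r}R$ is one-dimensional. Let $\Delta=\sum\Delta_Ye_Y$ generate it. Then $\partial\Delta=0$, and $\Delta_Y\ne0$ exactly when $E\setminus Y$ is a basis.

Let $\mathcal K$ be a component of $\Gamma(M)$, and put
$$\Phi=\sum_{Y:\ E\setminus Y\in\mathcal K}\Delta_Ye_Y,\qquad \partial\Phi=\sum_{|Y|=2r-1}\eta_Y\,e_Y\quad(\eta_Y\in V).$$
For $u\in E$, let $\iota_u$ be contraction with the $u$-th coordinate, so that $\partial=\sum_ua_u\iota_u$. For $\gamma\in V^*$, put $\iota_\gamma=\sum_u\gamma(a_u)\iota_u$.

**Step 1: the relations satisfied by $\Phi$.** Suppose $Y=B\sqcup I$, where $B$ is a basis and $I$ is independent of size $r-n$, with $n\ge1$. Let $\gamma_1,\dots,\gamma_n\in V^*$ vanish on $I$. We claim that
$$(\iota_{\gamma_1}\cdots\iota_{\gamma_n}\Phi)_Y=0. \tag{7}$$
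The same expression for $\Delta$ is zero, because each $\iota_\gamma$ kills $R$. It equals
$$\sum_{U}\pm\Delta_{Y\cup U}\det\big(\gamma_j(a_u)\big)_{j\le n,\ u\in U},$$
where $U$ ranges over the $n$-subsets of $E\setminus Y$. For each nonzero term, the sets $B$, $I\cup U$ and $E\setminus(Y\cup U)$ form a $3$-partition. Thus $E\setminus(Y\cup U)\in\mathcal K$ if and only if $B\in\mathcal K$. Passing from $\Delta$ to $\Phi$ therefore keeps all these terms or none. This proves (7).

**Step 2: $\eta_Ye_Y\in K_{T_Y}$ whenever $|Y|=2r-1$.** If $d_Y(T_Y)<0$, there is nothing to prove. Otherwise we must show that $\eta_Y\in T_Y$.

Let $v\notin T_Y$. Every subspace containing $v$ has $d_Y\ge1$. By matroid partition, $Y+v$ splits into two bases $B$ and $I+v$. By (7), $\eta_Y\in\operatorname{span}I$, so $\eta_Y\ne v$, as required.

Define $c_0\in C_0^1$ by placing $\eta_Ye_Y$ at the flat $T_Y$. Then $bc_0=\partial\Phi$, so $\partial c_0$ is a $b$-cycle.

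**Step 3: $\partial c_0$ is a $b$-boundary.** Fix $Y$ of size $2r-2$, and put $T=T_Y$. By Lemma 6.2(1), we may assume $d_Y(T)=0$. We work in the sparse quotient $V/T$, and write bars for images in it.

The $Y$-component of $\partial c_0$ is
$$\sum_{u\notin Y}\varepsilon_u\,a_u\eta_{Y+u}\,[T_{Y+u}],\qquad\text{where }\iota_ue_{Y+u}=\varepsilon_ue_Y .$$
The function $d_{Y+u}$ is obtained from $d_Y$ by subtracting $1$ on the subspaces containing $a_u$. Consequently, if $\bar a_u$ is a nonzero vector of a point $P$, then $T_{Y+u}/T=P$, and $\bar\eta_{Y+u}\in P$ by Step 2. In all other cases $T_{Y+u}=T$, and either $\bar a_u=0$ or, by Step 2, $\bar\eta_{Y+u}=0$.

For each point $P$, put
$$\tau_P=\sum_{u\notin Y,\ 0\ne\bar a_u\in P}\varepsilon_u\,\bar a_u\otimes\bar\eta_{Y+u}\ \in\ P\otimes P .$$
Under the quasi-isomorphism of Lemma 6.2(2), the $Y$-component of $\partial c_0$ maps to the family of images of the $\tau_P$ in $S^2P$. So it suffices to show that each $\tau_P$ is alternating.

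Their sum is
$$\tau=\sum_P\tau_P=\sum_{u,u'}(\iota_u\iota_{u'}\Phi)_Y\ \bar a_u\otimes\bar a_{u'},$$
which is alternating. By matroid partition, $Y\cap T$ splits into two bases of $T$. Hence every partition of $Y\setminus T$ into a basis and an independent set of $V/T$ extends to such a partition $Y=B\sqcup I$ in $V$, with $T\subseteq\operatorname{span}I$. So (7), with $n=2$, says that $\tau$ satisfies the hypothesis of Lemma 6.4 in $V/T$.

It follows that $\tau\in\sum_P\bigwedge^2P$. The spaces $P\otimes P$ are independent by Lemma 4.2(1), so $\tau_P\in\bigwedge^2P$ for every $P$.

**Step 4: conclusion.** By Proposition 6.3(2), $\partial\Phi=\partial\Psi$ for some $\Psi\in\sum_WK^0_W$. By Lemma 6.1,
$$\Phi-\Psi=\lambda\Delta\quad\text{for some }\lambda\in\mathbb F .$$
Let $B$ be any usable basis, and put $Y=E\setminus B$. Since $Y$ is a union of two bases, $d_Y(W)\ge0$ for every $W$. Therefore $\Psi_Y=0$, and $\Phi_Y=\lambda\Delta_Y$ with $\Delta_Y\ne0$.

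Taking $B\in\mathcal K$ gives $\lambda=1$. Then $\Phi_{E\setminus B}\neq0$ for every usable basis $B$, so every usable basis belongs to $\mathcal K$. Thus $\Gamma(M)$ is connected. This proves Theorem 2.2, and with it Theorem A. ∎

## References

[BCLLM] S. Backman, N. Cheung, M. Lasoń, G. Liu, M. Michałek, *The Gröbner version of White's conjecture is false*, arXiv:2606.13960.

[Bl] J. Blasiak, *The toric ideal of a graphic matroid is generated by quadrics*, Combinatorica 28 (2008), 283–297.

[Bo] J. Bonin, *Basis-exchange properties of sparse paving matroids*, Adv. Appl. Math. 50 (2013), 6–15.

[DFMR] J. A. De Loera, L. Ferroni, S. Morales, J. Rambau, *There are matroid toric ideals without quadratic Gröbner bases*, arXiv:2606.11014.

[Ed] J. Edmonds, *Minimum partition of a matroid into independent subsets*, J. Res. Nat. Bur. Standards 69B (1965), 67–72.

[Er] E. Ercan, *White's conjecture, exchange defects and sharp Gröbner bounds for matroids*, arXiv:2612.02473.

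[GGMS] I. Gelfand, M. Goresky, R. MacPherson, V. Serganova, *Combinatorial geometries, convex polyhedra, and Schubert cells*, Adv. Math. 63 (1987), 301–316.

[Gr] C. Greene, *A multiple exchange property for bases*, Proc. Amer. Math. Soc. 39 (1973), 45–50.

[HH] J. Herzog, T. Hibi, *Discrete polymatroids*, J. Algebraic Combin. 16 (2002), 239–268.

[HLMMV] T. Hibi, M. Lasoń, K. Matsuda, M. Michałek, M. Vodička, *Gorenstein graphic matroids*, arXiv:1905.05418.

[Ka] K. Kashiwabara, *The toric ideal of a matroid of rank 3 is generated by quadrics*, Electron. J. Combin. 17 (2010), R28.

[Lar] M. Larson, *Counterexamples to two conjectures about matroids*, arXiv:2607.02208.

[Las] M. Lasoń, *On the toric ideals of matroids of a fixed rank*, arXiv:1601.08199.

[LM14] M. Lasoń, M. Michałek, *On the toric ideal of a matroid*, Adv. Math. 259 (2014), 1–12.

[LM20] M. Lasoń, M. Michałek, *Gorenstein matroids*, arXiv:2005.08359.

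[Sch] A. Schrijver, *Combinatorial Optimization: Polyhedra and Efficiency*, Springer, 2003.

[Wh77] N. White, *The basis monomial ring of a matroid*, Adv. Math. 24 (1977), 292–297.

[Wh80] N. White, *A unique exchange property for bases*, Linear Algebra Appl. 31 (1980), 81–91.

[YY] Yu and Yuen, *White's conjecture for paving matroids*, arXiv:2510.04163.
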